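\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ssc}{{\rm sc}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rr}{R}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\vcd}{vcd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Galois cohomology over real surfaces]
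{Galois cohomology of reductive algebraic groups\\ over function fields of real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be the function field of a real surface, and let $G$ be a simply connected semisimple $k$-group. At each ordering of $k$, a theorem of Borovoi attaches to a class in $H^1(k,G)$ an orbit of a Weyl group. We prove that these orbits determine the class, provided that the trialitarian factors of $G$, if any, become quasi-split over $k(\sqrt{-1})$. In particular, the Hasse Principle Conjecture~II holds over $k$ for all groups of types $E_6$, $E_7$, and $E_8$.

When $G$ splits over $k(\sqrt{-1})$, for instance when $G$ is defined over $\R$, we also determine which families of orbits occur. This gives a combinatorial description of $H^1(k,G)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective geometrically connected surface over $\R$. Write $k=\R(S)$ and $K=k(\sqrt{-1})$. Our aim is to describe the Galois cohomology of reductive groups over $k$ by means of orbits of Weyl groups.

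The model is the case of the ground field $\R$. Extending a result of Borel and Serre \cite{BS} on compact groups, Borovoi \cite{Bo}, Theorem 3.1, proved that for a connected reductive $\R$-group $G$ the natural map
\begin{equation}\label{e:Bo}
H^1(\R,T)/W_0\longrightarrow H^1(\R,G)
\end{equation}
is bijective. Here $T$ is a fundamental torus, that is, the centralizer of a maximal compact torus $T_0$, and $W_0=N_G(T_0)/T$ acts by $[z]*[n]=[n^{-1}z\bar n]$. Explicit computations, and extensions to other real groups, can be found in \cite{AT}, \cite{BoT}, \cite{BGR}, and \cite{BdG}.

By Tarski's principle, \eqref{e:Bo} is bijective over every real closed field. Hence a class over any field gives a Weyl group orbit at each ordering. For function fields of real curves, and more generally in virtual cohomological dimension $\le1$, Scheiderer \cite{Sch} proved that these orbits determine the class. In virtual cohomological dimension $2$, the same assertion for simply connected groups is the Hasse Principle Conjecture~II of Colliot-Th\'el\`ene and Scheiderer. Bayer-Fluckiger and Parimala \cite{BP} proved it for the classical groups and for types $G_2$ and $F_4$. Chernousov \cite{Ch} treated the neutral class for quasi-split groups of types ${}^{3,6}D_4$, $E_6$, and $E_7$.

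Our main result is Theorem \ref{t:main}. Its first part proves the conjecture over $k=\R(S)$ for every group of type $E_6$, $E_7$, or $E_8$, with no condition on the splitting field or the Tits algebras. Its second part identifies $H^1(k,G)$, for $G$ split by $K$, with an explicit set of colorings of $S(\R)$ by Weyl group orbits. This is the two-dimensional form of \eqref{e:Bo}. Corollary \ref{c:red} treats arbitrary connected reductive real groups. We do not settle the conjecture for trialitarian groups that are not quasi-split over $K$, nor for general fields of virtual cohomological dimension $2$. In dimension $3$ the theorem fails; see Example \ref{ex:SU2}.

Both parts are deduced from Proposition \ref{p:approx}, which produces rational sections of a family of open semialgebraic sets over $S(\R)$. Its prototypes, which concern the sign of one function and the signature of a quadratic form, are the separation theorem of \cite{AAB} and the representation theorem of Becker and Br\"ocker \cite{BB}. We also use the familiar device of intersecting a parabolic subgroup over $K$ with its conjugate; compare Weisfeiler \cite{We} and Chernousov \cite{Ch}.

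\section{Preliminaries}

All fields have characteristic $0$, and $\vcd F$ denotes the cohomological dimension of $F(\sqrt{-1})$. A torsor over $F$ is \emph{locally trivial} if it has a point over every real closure of $F$. This property persists under field extension. ``Simply connected group'' means ``simply connected semisimple group''. We use the following theorems.

\begin{enumerate}
\item[(A)] If $\vcd F\le1$, then a homogeneous space of a connected linear $F$-group has an $F$-point as soon as it has a point over every real closure of $F$; see \cite{Sch}.
\item[(B)] If $\vcd F\le2$, then a locally trivial torsor under a simply connected $F$-group of classical (non-trialitarian) type, or of type $G_2$ or $F_4$, is trivial; see \cite{BP}.
\item[(C)] Let $G$ be a simply connected group over the function field $K$ of a complex surface. Then $H^1(K,G)=1$; see \cite{dJHS}, Theorem 1.5. If all simple factors of $G$ are of type $A$, then $H^1(K,G/Z(G))\to H^2(K,Z(G))$ is surjective; see \cite{CGP}, Theorem 2.1, and \cite{dJ}.
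\item[(D)] Every open orbit of a connected real form of a complex semisimple group on a flag manifold of that complex group is simply connected; see Wolf \cite{Wo}, Theorem 5.4.
\end{enumerate}

We use freely the elimination of quantifiers, the Artin--Lang theorem, and Hardt's triviality theorem; see \cite{BCR}. We use the \L ojasiewicz inequality in the following form; see \cite{DM}. Let $A$ be a compact subanalytic set and $h$ an analytic function near $A$. If a globally subanalytic function $u$, defined on a subset of $A\setminus\{h=0\}$, is bounded near each point of $A\setminus\{h=0\}$, then $|u|\le c|h|^{-n}$ for some $c$ and $n$.

We recall some results of Bruhat and Tits \cite{BT}, Sections 4.6, 5.1, and 5.2. Let $L$ be a henselian discretely valued field with valuation ring $\cO$ and residue field $F$. Let $\breve L$ be its maximal unramified extension, and set $\Gamma=\Gal(\breve L/L)$. Let $G$ be a simply connected $L$-group. A closed alcove is a strict fundamental domain for the action of $G(\breve L)$ on its building, so each facet has a \emph{type}, which is a face of this alcove. There exist $\Gamma$-stable facets, and the maximal ones are conjugate under $G(L)$. Hence $\Gamma$-stable facets of the same type are conjugate under $G(L)$.

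The stabilizer of a $\Gamma$-stable facet $\cF$ is $\cG_\cF(\breve\cO)$, where $\cG_\cF$ is a smooth affine $\cO$-model of $G$ with connected fibers. The facets containing $\cF$ in their closure correspond $\Gamma$-equivariantly to the parabolic subgroups of the geometric special fiber, and types correspond to conjugacy classes. The subgroups $\cG_\cF(\cO)$ generate $G(L)$. Finally, if $G$ extends to a semisimple $\cO$-group $\cG$, then
\begin{equation}\label{e:plus}
G(L)=\cG(\cO)\cdot G(L)^+,
\end{equation}
where $G(L)^+$ is the subgroup generated by the unipotent elements. See Gille \cite{Gi}, Lemme 4.5, for the isotropic simple factors; for an anisotropic group one has $G(L)=\cG(\cO)$.

\begin{lemma}\label{l:hensel}
Let $L$, $F$, and $G$ be as above, and assume that $\vcd F\le1$. Then every locally trivial $G$-torsor is trivial. Consequently, two classes in $H^1(L,G)$ that agree over all real closures are equal.
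\end{lemma}

\begin{proof}
The second assertion follows from the first by twisting. By (A) the torsor splits over $\breve L$, so it is given by a cocycle $z\colon\Gamma\to G(\breve L)$. For an ordering $P$ of $F$, let $L_P$ be the unramified extension whose residue field is the real closure $F_P$, and set $\Gamma_P=\Gal(\breve L/L_P)$. Since $\vcd L_P\le1$, by (A) the restriction of $z$ to $\Gamma_P$ is a coboundary.

Let $\cF$ be a maximal $\Gamma$-stable facet, and let $\cF'$ be a maximal stable facet for the action twisted by $z$. The two actions agree on types. Let $I$ and $I'$ be the types of $\cF$ and $\cF'$, and let $I''$ be the smallest face whose closure contains both. Over $L_P$ the two actions are conjugate, so a maximal $\Gamma_P$-stable facet has faces of types $I$ and $I'$. Hence $\cF$ lies in the closure of a $\Gamma_P$-stable facet of type $I''$. This holds for every $P$. Applying (A) to the corresponding variety of parabolic subgroups, we see that $\cF$ lies in the closure of a $\Gamma$-stable facet of type $I''$. Thus $I=I''$, and by symmetry $I'=I''$.

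After replacing $z$ by a cohomologous cocycle, we may therefore assume that $\cF'=\cF$. Then $z$ defines a $\cG_\cF$-torsor over $\cO$. Write $z_\gamma=h^{-1}\gamma(h)$ for $\gamma\in\Gamma_P$. The facet $h\cF$ is $\Gamma_P$-stable, so $h\cF=h_0\cF$ with $h_0\in G(L_P)$. The element $h_0^{-1}h\in\cG_\cF(\breve\cO)$ also splits $z$ on $\Gamma_P$. Thus the special fiber of our torsor is locally trivial. It has an $F$-point by (A), and this point lifts by Hensel's lemma.
\end{proof}

We introduce the local fields attached to $S$. For an irreducible curve $v\subset S$, let $k_v$ be the completion of $k$ at $v$. For $x\in S(\R)$, let $k_x$ be the field of real meromorphic germs at $x$. It is the fraction field of $\R\{s,t\}$, where $s,t$ are local coordinates.

A \emph{branch} at $x$ is the real zero set $b$ of an irreducible element $g\in\R\{s,t\}$, provided that this germ is not reduced to $x$. Let $k_b$ be the $g$-adic completion of $k_x$, with valuation ring $\cO_b$. Its residue field $F_b$ is isomorphic to the fraction field of $\R\{\tau\}$, so $\vcd F_b=1$. The two orderings of $F_b$ correspond to the two halves of $b$. The four orderings of $k_b$ record the sign of a germ on the two sides of each half, and each of them defines the $g$-adic topology.

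In what follows, $D$ is a divisor on $S$ with strict normal crossings. By \emph{enlarging} $D$ we mean adding curves to it and then blowing up points on it, so as to restore strict normal crossings. The next lemma is close in spirit to the acyclicity theorem of Gille and Pianzola \cite{GP}.

\begin{lemma}\label{l:point}
Let $E$ be a locally trivial torsor under a simply connected $k$-group $G$. If $D$ is sufficiently large, then $E(k_x)\ne\emptyset$ for all $x\in D(\R)$.
\end{lemma}

\begin{proof}
Let $G_0$ be the split form of $G$. The variety $E$ is the twist of the variety $G_0$ by a torsor under $G_0\rtimes\Aut(G_0)$. This torsor is induced from a torsor under a finite $\R$-subgroup $\Phi$; see \cite{CGR}, Theorem 1.2. Assume that the $\Phi$-torsor is unramified outside $D$. Choose coordinates at $x$ with $D\subset\{st=0\}$. By Abhyankar's lemma, $E_{k_x}$ is given, for some $n$, by a cocycle
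\[
\Gal\big(k_x(\sqrt{-1},s^{1/n},t^{1/n})/k_x\big)\longrightarrow\Phi(\C).
\]

Let $k_m$ be the fraction field of $\R\{s,t/s^m\}$. Every nonzero element of this ring becomes a unit times a monomial when $m$ increases. Hence the union of these henselian local rings is a henselian valuation ring of rank two. It follows that $\bigcup_m k_m$ is henselian for the $t$-adic valuation, and its residue field is the fraction field of $\R\{s\}$. By Lemma \ref{l:hensel} we have $E(k_m)\ne\emptyset$ for some $m$, which we may take divisible by $n$. Then the Galois group acts on $t^{1/n}$ and on $(t/s^m)^{1/n}$ in the same way. Therefore the isomorphism $k_x\to k_m$ given by $s\mapsto s$, $t\mapsto t/s^m$ carries $E_{k_x}$ to $E_{k_m}$, and so $E(k_x)\ne\emptyset$.
\end{proof}

\begin{lemma}\label{l:WA}
Let $G$ be a simply connected $k_x$-group, and let $b_1,\dots,b_r$ be distinct branches at $x$. Then $G(k_x)$ is dense in $\prod_jG(k_{b_j})$.
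\end{lemma}

\begin{proof}
We follow Harder's method of approximating tori. For a torus $T$ over a field $F$, let $RT(F)$ denote the subgroup of elements that are $R$-equivalent to $1$. It contains the norms from any splitting field of $T$. If $1\to T''\to T'\to T\to1$ is a flasque resolution, with $T'$ quasi-trivial, then $RT(L)$ is the image of $T'(L)$ for every $L\supset F$; see \cite{CS}. A flasque torus over a real closed field has trivial $H^1$. By (A) it follows that $RT(F)=T(F)$ when $\vcd F\le1$.

Write $L=k_{b_1}$ and $F=F_{b_1}$. Let $H$ be the closed subgroup of those $g\in G(L)$ for which $(g,1,\dots,1)$ lies in the closure of $G(k_x)$. It suffices to show that $H=G(L)$.

Let $T$ be a maximal torus of $G_L$. By approximating a regular element of $\Lie T$, we find $h\in G(L)$, arbitrarily close to $1$, such that $hTh^{-1}$ is defined over $k_x$. Quasi-trivial tori satisfy weak approximation, so $h\,RT(L)\,h^{-1}\subset H$. Thus $RT(L)\subset H$ for every torus $T\subset G_L$.

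Now let $g\in\cG_\cF(\cO)$. The semisimple part of its reduction lies in an $F$-torus $\overline T$ of the special fiber. This torus lifts to a subtorus of $\cG_\cF$, which is isomorphic to $\overline T\times_F\cO$ because $\cO\simeq F[[t]]$. Since $\overline T(F)=R\overline T(F)$, after multiplying $g$ by an element of $H$ we may assume that its reduction is unipotent. By density we may also assume that $g$ is semisimple, say $g\in T(L)$ for a maximal torus $T$.

Using a closed embedding $\cG_\cF\subset\GL_{n,\cO}$, we see that all characters of $T$ take values at $g$ that are principal units in a splitting field $L'$ of $T$. The group of principal units is uniquely divisible. Hence $g$ is an $[L':L]$-th power in $T(L)$, and so $g\in RT(L)\subset H$. Since the groups $\cG_\cF(\cO)$ generate $G(L)$, the lemma follows.
\end{proof}

In the rest of this section, $G$ is a simply connected $k$-group that splits over $K$. A bar denotes conjugation in $K/k$. The Weil restriction of the flag variety of $G_K$ is rational, so there is a Borel subgroup $B\subset G_K$ that is opposite to $\bar B$. Then $B\cap\bar B=T_K$ for a maximal $k$-torus $T$.

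Let $\Pi$ be the set of simple roots $\alpha$ with $\bar\alpha=-\alpha$. The remaining simple roots are interchanged in pairs by $\alpha\mapsto-\bar\alpha$. For $\alpha\in\Pi$, conjugation acts on the corresponding subgroup $\SL_2(K)$ by
\begin{equation}\label{e:SL2}
\begin{pmatrix}p&p'\\ q&q'\end{pmatrix}\longmapsto
\begin{pmatrix}\bar q'&c_\alpha\bar q\\ c_\alpha^{-1}\bar p'&\bar p\end{pmatrix}
\quad\text{for some }c_\alpha\in k^\times .
\end{equation}
Let $L\supset k$ be a field not containing $\sqrt{-1}$, and write $L'=L(\sqrt{-1})$. For $y\in(L^\times)^\Pi$ set
\[
z(y)=\prod_{\alpha\in\Pi}\alpha^\vee(y_\alpha),\qquad c_\alpha(y)=c_\alpha\cdot\alpha(z(y)).
\]
The simple coroots form a basis of the cocharacter group. Hence $y\mapsto z(y)$ identifies $H^1(L,T)$ with $(L^\times/\text{norms from }L')^\Pi$.

The following lemma is an analogue of Witt's chain equivalence theorem. For related results see \cite{We} and \cite{KHM}.

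\begin{lemma}\label{l:chain}
Every class in $H^1(L'/L,G)$ is represented by some $z(y)$. The cocycles $z(y)$ and $z(y')$ are cohomologous in $G$ if and only if $y'$ is obtained from $y$ by a sequence of moves of the following form: multiply one coordinate $y_\alpha$ by a nonzero element $p\bar p-c_\alpha(y)q\bar q$, where $p,q\in L'$.
\end{lemma}

\begin{proof}
Let $U$ be the unipotent radical of $B$, and fix $z\in G(L')$ with $z\bar z=1$. Call a point $gB$, $g\in G(L')$, \emph{general} if $g^{-1}z\bar g\in UT\bar U$. This says that $gBg^{-1}$ is opposite to its conjugate in ${}_zG$, and it defines a nonempty open subset of the rational variety $\Rr_{L'/L}(G/B)$. For a general point, the cocycle condition gives $g^{-1}z\bar g=ut\bar u^{-1}$, where $u\in U(L')$ and $t$ is a cocycle in $T$. The class of $t$ in $H^1(L,T)$ depends only on $gB$, and the classes obtained are exactly those that map to $[z]$. This proves the first assertion.

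We show that any two general points are joined by a gallery of general points. Fix a reduced word for the longest element of the Weyl group. The galleries of this type starting at a given general point form a Bott--Samelson variety, which the endpoint map sends birationally to $G/B$. In its Weil restriction, the galleries of general points form an open subset, and this subset contains the constant gallery. Thus each general point is joined to all $L$-points of a dense open subset, and the claim follows.

It remains to compare adjacent general points. We may assume that $z=z(y)$ and that the points are $B$ and $gB$, with $g$ in the subgroup $\SL_2(L')$ of a simple root $\alpha$. Suppose that $\alpha\in\Pi$, and let $(p,q)$ be the first column of $g$. By \eqref{e:SL2}, the lower right entry of $g^{-1}z\bar gz^{-1}$ is $a=p\bar p-c_\alpha(y)q\bar q$. Hence $gB$ is general if and only if $a\ne0$, and then $t=\alpha^\vee(a^{-1})z$. This gives exactly the stated moves.

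Suppose that $\alpha\notin\Pi$. If $g$ represents the reflection $s_\alpha$, then $g^{-1}z\bar g$ represents $s_\alpha s_{\bar\alpha}\neq1$, so $gB$ is not general. Otherwise we may take $g\in U_{-\alpha}$. Then $z\bar gz^{-1}\in U_{-\bar\alpha}$ commutes with $g$, and $t=z$.
\end{proof}

Now let $L$ be real closed. Then $T_L$ has no real roots, so it is a fundamental torus, and
\[
H^1(L,T)=\Lambda:=\{\pm1\}^\Pi .
\]
Call the change of the coordinate $\epsilon_\alpha$ of $\epsilon\in\Lambda$ a \emph{flip} if $c_\alpha(\epsilon)>0$. Comparing Lemma \ref{l:chain} with \eqref{e:Bo}, we see that the $W_0$-orbits in $\Lambda$ are the equivalence classes generated by flips. We identify the elements of $\Lambda$ with the open orthants of $\R^\Pi$.

\begin{lemma}\label{l:cone}
For every $W_0$-orbit $O\subset\Lambda$ there is a contractible open semialgebraic set $\Omega_O\subset\R^\Pi$ with the following properties. It contains the orthants belonging to $O$ and meets no other orthant. It contains the open facet between any two orthants of $O$ that are related by a flip.
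\end{lemma}

\begin{proof}
Let $\Sigma$ be the root system with basis $\Pi$, with Weyl group $W$, coroot lattice $Q^\vee$, and closed dominant chamber $C_0$. Fix $\epsilon\in O$, and choose a coweight $\eta$ such that, for $\alpha\in\Pi$, the integer $\langle\alpha,\eta\rangle$ is odd if and only if $c_\alpha(\epsilon)>0$. Identify $\epsilon\cdot\nu(-1)\in\Lambda$ with $\eta+\nu\in(\eta+Q^\vee)/2Q^\vee$. Then $s_\alpha$ acts as the flip when the flip is allowed, and trivially otherwise. Thus $O=W\eta$.

The stabilizer of $\eta/2$ in the affine Weyl group is generated by reflections. Hence the stabilizer of $\eta\bmod 2Q^\vee$ in $W$ is the Weyl group of
$\Sigma_c=\{\beta\in\Sigma\mid\langle\beta,\eta\rangle\text{ is even}\}$.
Let $C$ be an open chamber of $\Sigma_c$. Then $w^{-1}C_0\mapsto w\eta$ is a bijection from the set of chambers of $\Sigma$ that meet $C$ onto $O$. For $\xi\in C\cap w^{-1}C_0$, let $\iota(\xi)\in\R^\Pi$ be the point in the closure of the orthant $w\eta$ whose coordinates have absolute values $\langle\alpha,w\xi\rangle$.

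Let $I=\{\alpha\in\Pi\mid\langle\alpha,w\xi\rangle=0\}$. Since $\xi\in C$, every root in the span of $I$ has odd pairing with $w\eta$. So no sum of two elements of $I$ is a root, and $I$ consists of orthogonal roots. The chambers containing $\xi$ therefore correspond exactly to the $2^{|I|}$ orthants that agree with $w\eta$ outside $I$. It follows that $\iota$ is a well defined, injective, piecewise linear open map. We set $\Omega_O=\iota(C)$. It is contractible because $C$ is convex. A flip corresponds to the wall of a root outside $\Sigma_c$, which gives the last property.
\end{proof}

\section{An approximation theorem}

Write $S^\circ=S\setminus D$ and $V=S^\circ(\R)$. Let $\cY\to S^\circ$ be a smooth quasi-projective morphism with generic fiber $Y$, and let $\Omega\subset\cY(\R)$ be an open semialgebraic set. We make three assumptions.
\begin{enumerate}
\item[(i)] $Y$ is a homogeneous space of a connected linear $k$-group $J$.
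\item[(ii)] $\cY$ is covered by open \emph{charts} isomorphic to $\A^N_{S^\circ}$. The complement of one of them, the \emph{main chart}, has real codimension $\ge2$ in every fiber of $\cY(\R)\to V$.
\item[(iii)] $\Omega\to V$ is a locally trivial fibration with nonempty, connected, simply connected fibers.
\end{enumerate}
We write points of the main chart as vectors. A point of $\cY$ with values in a field \emph{lies in} $\Omega$ if it satisfies the inequalities defining $\Omega$ at every ordering of that field. For $L\supset k$, let $\Omega(L)\subset Y(L)$ be the set of such points.

Let $b$ be a branch. A \emph{path} is a rational map $\gamma\colon\A^1\dashrightarrow Y$ over $k_b$ which, over each real closure of $k_b$, is defined on $[0,1]$ and maps $[0,1]$ into $\Omega$. Two points of $\Omega(k_b)$ are \emph{linked} if they are joined by a chain of paths. If $b\not\subset D$, we call a point of $Y(k_b)$ \emph{integral} if it belongs to $\cY(\cO_b)$ and its reduction lies in $\Omega$. Since $\Omega$ is open, integral points belong to $\Omega(k_b)$.

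\begin{lemma}\label{l:general}\
\begin{enumerate}
\item[\rm(a)] The classes of linked points are open in $Y(k_b)$.
\item[\rm(b)] Linked points of $k_b^N$ are joined by a chain of paths in the main chart.
\item[\rm(c)] Every integral point is linked to an integral point belonging to $\cO_b^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
A sufficiently short segment in a chart, starting in $\Omega(k_b)$, is a path. This gives (a).

We prove (b). If $\gamma$ is a path, then so is $j\gamma$ for $j\in J(k_b)$ close to $1$. Let $R$ be a real closure of $k_b$. By (i) and (ii), the set of $j\in J(R)$ for which $j\gamma([0,1])$ leaves the main chart has dimension at most $\dim J-1$. Every neighborhood of $1$ in $J(k_b)$ is Zariski dense. So a single $j$ close to $1$ moves a given chain into the main chart, and we restore its endpoints by short segments.

For (c), choose a chart containing the given $\cO_b$-point, and add to it a vector $\delta\in\cO_b^N$ in this chart. If the reduction of $\delta$ is small at both orderings of $F_b$, then the segment is a path and the new point is integral. If this reduction is also general, then the new point reduces into the main chart.
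\end{proof}

We say that $y\in k_x^N$ is \emph{good} at a point $p$ near $x$ if $p\in V$, the germ $y$ is analytic at $p$, and $y(p)\in\Omega$. An element of $k_x^N\cap\Omega(k_x)$ is good near $x$ outside a finite union of branches. Indeed, goodness is decided by the signs of finitely many nonzero germs, and their signs on each complementary sector are those of an ordering of $k_x$.

The next lemma modifies a germ along one branch without creating new bad points.

\begin{lemma}\label{l:cutoff}
Let $y\in k_x^N$ be good near $x$ outside a finite union of branches. Let $b$ be a branch at $x$, and let $y^*\in k_b^N$ be linked to $y$. Then there is $y'\in k_x^N$ such that:
\begin{enumerate}
\item[\rm(a)] $y'$ is arbitrarily close to $y^*$ at $b$, and arbitrarily close to $y$ at finitely many other given branches;
\item[\rm(b)] near $x$, the germ $y'$ is good at every point outside $b$ at which $y$ is good.
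\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:general}(b) we may use paths in the main chart. Such a path can be written as $\gamma(\mu)=\gamma(0)+\mu\,p(\mu)/q(\mu)$, where $p$ is a polynomial vector, $q$ is a polynomial, $q(0)=1$, and $q$ has no zero on $[0,1]$ in any real closure. It remains a path after a small change of $\gamma(0)$ and of the coefficients. Since $k_x$ is dense in $k_b$, induction on the length of the chain reduces us to one path, with coefficients in $k_x$, such that $\gamma(0)=y$ and $\gamma(1)=y^*$.

Let $g=0$ be the equation of $b$. The path condition is a condition on the signs of finitely many germs. Hence there is an open subanalytic neighborhood $H$ of $b\setminus\{x\}$ such that, at every point of $H\setminus b$ near $x$, the coefficients are analytic, $q$ has no zero on $[0,1]$, and $\gamma([0,1])\subset\Omega$.

Choose $h\in\R\{s,t\}$ prime to $g$ and vanishing at $x$. We require $h$ to vanish on the given branches, and on each branch other than $b$ on which $y$ fails to be good or a coefficient of $\gamma$ has a pole. By the \L ojasiewicz inequality, the following hold near $x$ outside $H\cup\{h=0\}$, for some $n$. We have $|g|\ge|h|^n$. The coefficients of $p$ and $q$ are bounded by $|h|^{-n}$. The ball of radius $|h|^n$ about $y$ lies in $\Omega$. Set
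\[
\chi=\frac{h^{2m(n+1)}}{h^{2m(n+1)}+g^{2m}},\qquad y'=\gamma(\chi).
\]
As $m\to\infty$, the element $\chi$ tends to $1$ at $b$ and to $0$ at the branches of $\{h=0\}$. This gives (a).

The function $\chi$ is analytic away from $x$ and takes values in $[0,1]$. Hence $y'$ is good on $H\setminus b$. Outside $H\cup\{h=0\}$ we have $\chi\le h^{2m}$, so for large $m$ we obtain $|y'-y|<|h|^n$, and $y'$ is good. Finally, for large $m$ the difference $y'-y$ is analytic and zero along each branch of $\{h=0\}$, away from $x$. This gives (b).
\end{proof}

\begin{proposition}\label{p:approx}
Assume {\rm(i)--(iii)}. Suppose that we are given $y_v\in k_v^N\cap\Omega(k_v)$ for each component $v$ of $D$ having real points, and $y_x\in k_x^N\cap\Omega(k_x)$ for each $x\in D(\R)$. Suppose that for each branch $b$ at $x$,\begin{enumerate}
\item[\rm(a)] if $b\subset v$, then $y_x$ is linked to $y_v$ over $k_b$;
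\item[\rm(b)] if $b\not\subset D$, then $y_x$ is linked to an integral point.
\end{enumerate}
Then $\Omega(k)$ is Zariski dense in $Y$.
\end{proposition}

\begin{proof}
We may assume that $S(\R)\ne\emptyset$. By a \emph{regular} function we mean an element of $k$ that is defined at every point of $S(\R)$. Choose a regular function $f\ge0$ with zero set $D(\R)$.

We first treat the general points of $D$. The spaces of orderings of the fields $k_v$ are compact. So there is $n$ such that, at every ordering of every $k_v$, the ball of radius $2f^n$ about $y_v$ lies in $\Omega$. By weak approximation, choose $y^0\in k^N$ such that $(y^0-y_v)/f^n$ has positive valuation for each $v$. Replacing each coordinate $p/q$ of $y^0$, with $p$ and $q$ regular, by $pq/(q^2+f^l)$ for large $l$, we may assume that $y^0$ is defined everywhere on $V$.

The point $y^0$ is linked to $y_v$ at every branch of $v$. Moreover, there is a finite set $Z\subset D(\R)$ such that the ball of radius $f^n$ about $y^0$ lies in $\Omega$ at all points of $V$ near $D(\R)\setminus Z$. Indeed, otherwise the semialgebraic set where this fails would contain one side of an arc of some $v$, and hence would contain an ordering of $k_v$.

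Next we treat a point $x\in Z$. Apply Lemma \ref{l:cutoff} successively to the finitely many branches on which $y_x$ is not good. As the target take $y^0$ for a branch of $D$, and an integral point of $\cO_b^N$ for any other branch $b$; this is allowed by Lemma \ref{l:general}. A germ close to such an integral point is good on $b\setminus\{x\}$. We obtain a germ $y'_x$ that is good at all points of $V$ near $x$, and such that
\[
\varphi_x=(y'_x-y^0)/f^n
\]
is analytic on a punctured neighborhood of $x$ and vanishes there on $D$.

Let $\beta_x$ be smooth functions with small disjoint supports, with $\beta_x=1$ near $x$. The map $y^0+f^n\sum_{x\in Z}\beta_x\varphi_x$ equals $y'_x$ near $x\in Z$, and it is within $f^n/2$ of $y^0$ near $D(\R)\setminus Z$. Hence it is a smooth section of $\Omega$ over $\{0<f\le\varepsilon\}$ for small $\varepsilon$.

The set $\{f\ge\varepsilon\}$ is a compact surface with boundary. By (iii), our section extends to a section $\tilde y$ of $\Omega$ over $V$. We may take $\tilde y$ smooth and transversal to a stratification of the complement of the main chart. By (ii), it then leaves the main chart only over a finite set $Z'\subset V$. Near each point of $Z'$ we replace $\tilde y$ by its Taylor polynomial of order one in another chart. This can be done by a $C^1$-small change, which does not alter $Z'$.

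Now $\varphi=(\tilde y-y^0)/f^n$ extends to a continuous map on $S(\R)\setminus(Z\cup Z')$, and it is meromorphic near each point of $Z\cup Z'$. Let $\rho\ge0$ be a regular function with zero set $Z\cup Z'$. The distance from $\tilde y$ to the complement of $\Omega$, divided by $f^n$, is bounded away from $0$ near each point of $S(\R)\setminus(Z\cup Z')$. By the \L ojasiewicz inequality there are $c>0$ and $m$ such that
\begin{equation}\label{e:ball}
\text{over $V\setminus Z'$, the ball of radius $c\rho^mf^n$ about $\tilde y$ lies in $\Omega$.}
\end{equation}

It remains to approximate $\varphi$ by a rational map. Near $x\in Z\cup Z'$, write a coordinate of $\varphi$ as $p/q$, where $p$ and $q$ are analytic and $q$ has no zero other than $x$. Let $p_1$ and $q_1$ be regular functions agreeing with $p$ and $q$ to high order at $x$. Let $r\ge0$ be a regular function that vanishes only at $x$, and to high order. Then $p_1q_1/(q_1^2+r)$ is defined on $S(\R)\setminus\{x\}$ and differs from $p/q$ by $o(\rho^m)$ at $x$.

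Subtract all these functions from $\varphi$, and then subtract a regular map with suitable jets at $Z\cup Z'$. In this way we find $\psi_0\in k^N$ such that $(\varphi-\psi_0)/\rho^m$ is continuous on $S(\R)$. By the Stone--Weierstrass theorem there is a regular map $\psi_1$ within $c/2$ of it. By \eqref{e:ball} and the Artin--Lang theorem,
\[
y^0+f^n\big(\psi_0+\rho^m(\psi_1+\delta)\big)\in\Omega(k)
\]
for all $\delta\in\R^N$ with $|\delta|<c/2$. These points are Zariski dense.
\end{proof}

\section{Main result}

Let $G$ be a simply connected $k$-group, and let $X$ be the space of orderings of $k$. For $P\in X$, choose a fundamental torus $T_P$ of $G$ over the real closure $k_P$, and let $W_P$ be the corresponding group $W_0$. By \eqref{e:Bo} we obtain a map
\[
\loc\colon H^1(k,G)\longrightarrow\prod_{P\in X}H^1(k_P,T_P)/W_P .
\]

If $G$ splits over $K$, we take for every $P$ the torus $T$ of Section 2, so that $H^1(k_P,T)=\Lambda$. A \emph{coloring} is a locally constant map $\phi$ from $X$ to the set of subsets of $\Lambda$ such that each $\phi(P)$ is a $W_P$-orbit. Thus a coloring assigns an orbit to each connected component of $S(\R)\setminus D$, for $D$ sufficiently large. If $G$ is defined over $\R$, we take $T$ defined over $\R$, and the set of colors is $H^1(\R,T)/W_0$.

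Let $v$ be an irreducible curve on a smooth projective model of $k$. Each ordering of $\R(v)$ lifts to exactly two orderings of $k$ that are compatible with the valuation of $v$, one on each side of the curve. We say that these two are \emph{opposite along $v$}. A coloring $\phi$ is \emph{admissible} if for every such $v$ there is $\lambda_v\in\Lambda$ with
\[
\lambda_v\,\phi(P)\cap\phi(P')\ne\emptyset\quad\text{whenever $P$ and $P'$ are opposite along $v$.}
\]

\begin{theorem}\label{t:main}
Let $k=\R(S)$, and let $G$ be a simply connected semisimple $k$-group.
\begin{enumerate}
\item[\rm(a)] Assume that the simple factors of $G$ of trialitarian type $D_4$, if any, are quasi-split over $K$. Then the map $\loc$ is injective.
\item[\rm(b)] Assume that $G$ splits over $K$. Then $\loc$ is a bijection from $H^1(k,G)$ onto the set of admissible colorings.
\end{enumerate}
\end{theorem}

\begin{proof}
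We begin with (a). By (C), twisting $G$ by a cocycle with values in $G$ does not change $G_K$. So it suffices to show that every locally trivial $G$-torsor $E$ is trivial. A finite extension of $k$ is the function field of a real or a complex surface. By Shapiro's lemma and (C), we may assume that $G$ is absolutely simple. By (B), we may assume that its type is ${}^{3,6}D_4$, $E_6$, $E_7$, or $E_8$. We treat the types in this order.

Let $\alpha$ be the simple root that is not orthogonal to the highest root, and let $I$ be the set of simple roots orthogonal to $\alpha$. Both are stable under all automorphisms of the Dynkin diagram. In the four cases, $I$ has type $\emptyset$, $A_2+A_2$, $A_5$, and $E_6$, respectively.

\emph{We show that $G_K$ has a parabolic subgroup of type $I$.} For $D_4$ this is our assumption, and a group of type $E_8$ splits over $K$ by (C). For $E_6$ and $E_7$, let $G^*$ be the quasi-split inner form of $G_K$, with center $\mu$. Let $H^*$ be the derived group of its standard Levi subgroup of type $I$. The fundamental weights of the two simple roots outside $I$ lie in the root lattice, so $\mu\subset H^*$.

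Let $\eta\in H^2(K,\mu)$, and write $Z^*=Z(H^*)$. By (C), the image of $\eta$ in $H^2(K,Z^*)$ comes from a class in $H^1(K,H^*/Z^*)$. This class lifts to $H^1(K,H^*/\mu)$, because $\eta$ dies in $H^2(K,Z^*/\mu)$. After modifying the lift by an element of $H^1(K,Z^*/\mu)$, we may assume that it maps to $\eta$. On the other hand, $H^1(K,G^*/\mu)\to H^2(K,\mu)$ is injective, by (C) and twisting. Hence $G_K$ is the twist of $G^*$ by a cocycle in $H^*/\mu$, and it has the required parabolic subgroup.

\emph{We reduce $E$ to a Levi subgroup.} Let $Y_0$ be the Weil restriction to $k$ of the variety of parabolic subgroups of type $I$ in $G_K$. It is rational, so we can choose such a subgroup $Q$ opposite to $\bar Q$. Write $Q\cap\bar Q=M_K$. Then $G/M$ is an open subset of $Y_0$. Twisting by $E$, we obtain a smooth morphism
\[
\pi\colon E\longrightarrow Y:=E\times^GY_0,
\]
which is an $M$-torsor over its image. Since $E(K)\ne\emptyset$ by (C), we have $Y\simeq Y_0$. Thus $Y$ is homogeneous under $J=\Rr_{K/k}G_K$. It is covered by finitely many translates of the Weil restriction of the big cell, which is an affine space.

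Enlarge $D$ so that Lemma \ref{l:point} applies, and so that all these objects extend over $S^\circ$. In particular, $G$ extends to a semisimple group scheme $\cG$, and $E$ extends to a $\cG$-torsor $\cE$. Since $E$ is locally trivial, we may assume that $\cE(\R)\to V$ is surjective. Set $\Omega=\pi(\cE(\R))$. Conditions (i) and (ii) hold, because in each fiber the complement of the big cell is a proper complex subvariety. The group of real points of a simply connected group is connected, so by (D) the fibers of $\Omega$ are connected and simply connected. By Hardt's theorem, (iii) holds after a further enlargement of $D$.

Let $v$ be a component of $D$ with real points. By Lemma \ref{l:hensel}, the set $E(k_v)$ is nonempty, and hence Zariski dense. Choose $e_v\in E(k_v)$ such that $y_v=\pi(e_v)$ lies in the main chart. For $x\in D(\R)$, Lemmas \ref{l:point} and \ref{l:WA} give $e_x\in E(k_x)$ that is close to $e_v$ at each branch $b\subset v$ through $x$. Then $y_x=\pi(e_x)$ lies in the main chart, and it satisfies condition (a) of Proposition \ref{p:approx} by Lemma \ref{l:general}(a).

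Let $b\not\subset D$ be a branch at $x$. The fiber of $\cE$ over $F_b$ is locally trivial, so $\cE(\cO_b)\ne\emptyset$ by (A) and Hensel's lemma. By \eqref{e:plus} we can write $e_x=e_0u_1\cdots u_r$, where $e_0\in\cE(\cO_b)$ and the $u_j\in G(k_b)$ are unipotent. The path
\[
\tau\longmapsto\pi\big(e_0\exp(\tau\log u_1)\cdots\exp(\tau\log u_r)\big)
\]
links $y_x$ to the integral point $\pi(e_0)$. Thus condition (b) holds as well.

By Proposition \ref{p:approx} there is $y\in\Omega(k)$ in the image of $\pi$. The fiber $\pi^{-1}(y)$ is a locally trivial $M$-torsor that induces $E$.

\emph{We show that every locally trivial $M$-torsor induces the trivial $G$-torsor.} Choose a maximal $k$-torus in $M$, and a system of simple roots for which $Q$ is standard. An element of the absolute Galois group of $k$ acts on the characters as $\pm w\theta$. Here $w$ lies in the Weyl group of $I$, $\theta$ is a diagram automorphism, and the sign is given by the action on $K$. Therefore it sends $\alpha$ and the fundamental weight $\omega_\alpha$ to $\pm\alpha$ and $\pm\omega_\alpha$.

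It follows that two simply connected subgroups are defined over $k$: the subgroup $G_\alpha$ of type $A_1$, and the subgroup $H$ corresponding to the simple roots other than $\alpha$. The type of $H$ is $3A_1$, $A_5$, $D_6$, or $E_7$. Since $\alpha$ is orthogonal to $I$, the $k$-torus $T_\alpha=\alpha^\vee(\Gm)$ is central in $M$, and $M$ normalizes $G_\alpha$. Since $\langle\omega_\alpha,\alpha^\vee\rangle=1$, we have
\[
M=T_\alpha\times M',\qquad\text{where }M'=\ker(\omega_\alpha|_M)\subset H .
\]
Write a locally trivial cocycle in $M$ as $z=z_1z_2$ accordingly. Both factors are locally trivial. By (B), the cocycle $z_1$ is trivial in the twisted group ${}_{z_2}G_\alpha\supset T_\alpha$. Hence $z$ is cohomologous to $z_2$ in $G$. The cocycle $z_2$ is trivial in $H$, by (B) or by the case $E_7$ already treated. This proves (a).

We turn to (b), where only the image of $\loc$ remains to be determined. By (C) and Lemma \ref{l:chain}, every class in $H^1(k,G)$ is represented by some $z(y)$. Its image under $\loc$ sends $P$ to the orbit of the sign vector of $y$ at $P$. This coloring is admissible, with $\lambda_v=((-1)^{v(y_\alpha)})_{\alpha\in\Pi}$.

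Conversely, let $\phi$ be admissible. It is determined by the signs of finitely many elements of $k^\times$. Enlarge $D$ so that it contains their zeros and poles, and those of the $c_\alpha$. Then $\phi$ assigns an orbit $O(U)$ to each connected component $U$ of $V$. Take $\cY=\A^\Pi_{S^\circ}$, with the group of translations as $J$, and set
\[
\Omega=\bigcup_U\,U\times\Omega_{O(U)} .
\]
Conditions (i)--(iii) hold by Lemma \ref{l:cone}. A vector with nonzero coordinates lies in $\Omega$ if and only if its sign vector belongs to the prescribed orbit at each ordering.

Let $v$ be a component of $D$ with real points, and let $t\in k$ be a uniformizer. For an ordering $\bar P$ of $\R(v)$, let $P^\pm$ be its lifts with $\pm t>0$. By admissibility we can choose $\epsilon(\bar P)\in\phi(P^+)$, locally constant in $\bar P$, with $\lambda_v\epsilon(\bar P)\in\phi(P^-)$. By Witt's theorem \cite{Wi}, every locally constant sign function on the orderings of $\R(v)$ is the sign of a rational function. Choose such a function for each coordinate of $\epsilon$, and lift it to a unit of $k_v$. Multiply by $t$ the coordinates at which $\lambda_v$ equals $-1$. We obtain $y_v\in\Omega(k_v)$.

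Let $x\in D(\R)$. Choose coordinates such that $D\subset\{st=0\}$ and $\{t=0\}$ is a component $v$ of $D$. By admissibility along $v$, the orbits attached to the four quadrants have representatives $\epsilon_+$, $\lambda_v\epsilon_+$, $\epsilon_-$, $\lambda_v\epsilon_-$. Their product is $1$. Hence they are the sign vectors of a vector $y_x$ of monomials $\pm s^it^j$, and $y_x\in\Omega(k_x)$.

We claim that for every branch $b$, any two points $y,y'\in\Omega(k_b)$ with nonzero coordinates are linked. The cocycles $z(y)$ and $z(y')$ are cohomologous over all real closures of $k_b$, and hence over $k_b$ by Lemma \ref{l:hensel}. So $y$ and $y'$ are related by the moves of Lemma \ref{l:chain}. At each ordering, a move either preserves the sign vector or changes it by a flip. By Lemma \ref{l:cone}, the segment joining the two ends of a move is a path. This proves the claim.

If $b\not\subset D$, there is an integral point with unit coordinates, because the signs at the two orderings of $F_b$ can be prescribed independently. Thus Proposition \ref{p:approx} applies. It gives $y\in\Omega(k)$ with nonzero coordinates, and $\loc[z(y)]=\phi$.
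\end{proof}

\begin{remark}
The proof shows that admissibility is a finite condition. It suffices to check it along the components of one divisor $D$ with strict normal crossings, chosen as in the proof of (b).
\end{remark}

Now let $G$ be an arbitrary connected reductive $\R$-group, and let $\rho\colon G^\ssc\to G$ be the simply connected cover of its derived group. Consider the abelianization map ${\rm ab}\colon H^1(k,G)\to H^1_{\rm ab}(k,G)$. Its fiber through $[z]$ is the image of $H^1(k,{}_zG^\ssc)$ under $[a]\mapsto[\rho(a)z]$; see Borovoi \cite{Bo98}, Section 3. The group
\[
C=\ker\big[H^1(k,Z(G^\ssc))\to H^1(k,Z(G))\big]
\]
acts by multiplication of cocycles on the cohomology of ${}_zG^\ssc$ over $k$ and over each $k_P$.

\begin{corollary}\label{c:red}
For every $z\in Z^1(k,G)$, the fiber of\/ ${\rm ab}$ through $[z]$ embeds into
\[
\Big(\prod_{P\in X}H^1(k_P,T_P)/W_P\Big)\Big/C,
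\]
where the $T_P$ are fundamental tori of ${}_zG^\ssc$. If ${}_zG^\ssc$ splits over $K$, then the image is the set of $C$-orbits of admissible colorings.
\end{corollary}

\begin{proof}
Since $G=\rho(G^\ssc)\cdot Z(G)$, two classes in $H^1(k,{}_zG^\ssc)$ have the same image in $H^1(k,G)$ if and only if they lie in the same $C$-orbit. The group ${}_zG^\ssc$ is an inner form of a real group, so it has no trialitarian factor. We apply Theorem \ref{t:main} to it.
\end{proof}

\begin{remark}
The restriction on trialitarian groups enters through the decomposition $M=T_\alpha\times M'$. For type $D_4$ this decomposition requires $Q$ to be a Borel subgroup.
\end{remark}

\section{Examples}

\begin{example}\label{ex:SU2}
Let $G={\rm SU}_2$. Then $H^1(k,G)$ is the quotient of $k^\times$ by the group of nonzero sums of four squares. There are two colors, $+1$ and $-1$. A coloring is admissible if and only if, along each curve, it changes either everywhere or nowhere. Here Theorem \ref{t:main} recovers two classical facts: such a coloring is the sign of a rational function, and a totally positive element of $k$ is a sum of four squares.

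The Motzkin polynomial $F(s,t)$ is nonnegative, but it is not a sum of three squares in $\R(s,t)$; see \cite{CEP}. By Cassels' theorem, $F(s,t)+u^2$ is not a sum of four squares in $\R(s,t,u)$. Thus $\loc$ is not injective over $\R(s,t,u)$, and the theorem does not extend to dimension~$3$.
\end{example}

\begin{example}
Let $G$ be the compact real group of type $E_8$, so that $H^1(k,G)$ classifies all $k$-groups of type $E_8$. The group $\Lambda$ is the root lattice modulo $2$, with its quadratic form $q$. There are three colors: the zero vector (the compact form), the $120$ vectors with $q=1$ (the form EIX), and the $135$ nonzero vectors with $q=0$ (the split form).

If $\lambda_v=0$, then opposite colors are equal. If $\lambda_v\ne0$, then the color opposite to the compact one is the color of $\lambda_v$. The identity $q(a+\lambda_v)=q(a)+q(\lambda_v)+\langle a,\lambda_v\rangle$ shows that every pair of noncompact colors is allowed in this case. Therefore the $k$-groups of type $E_8$ correspond bijectively to the three-colorings that obey two rules along each curve:
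\begin{enumerate}
\item if both sides are compact somewhere, then the two sides have the same color everywhere;
\item the pairs (compact, EIX) and (compact, split) do not both occur.
\end{enumerate}
For instance, over $\R(s,t)$ there is exactly one group that is compact on the positive quadrant and split on the other three. There is no group that is split on the positive quadrant and compact on the other three.
\end{example}

\begin{example}
Let $G$ and $G'$ be simply connected $k$-groups of type $E_6$ that are inner forms of each other and have the same Tits class. Then $G'$ is the twist of $G$ by a class in $H^1(k,G)$. Over a real closed field, distinct classes in $H^1$ of a simply connected group of type $E_6$ give non-isomorphic twists; see the tables in \cite{AT}. By Theorem \ref{t:main}(a), the groups $G$ and $G'$ are isomorphic if and only if they are isomorphic over every real closure of $k$. This includes the groups with nontrivial Tits algebras, which are not split by any quadratic extension.
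\end{example}

\end{document}
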